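\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=red,citecolor=blue]{hyperref}

\newcommand{\E}{\mathbb E}
\newcommand{\p}{\mathbb P}
\newcommand{\J}{\mathbf J}
\newcommand{\one}{\mathbf 1}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\gap}{\mathsf{gap}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\sign}{sign}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Aging for heavy-tailed spin glasses]{Aging in Glauber dynamics for heavy-tailed spin glasses}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

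\begin{abstract}
We prove that Glauber dynamics for the L\'evy spin glass with tail exponent $\alpha\in(0,1)$ ages on activated timescales if and only if the temperature is below the spin glass transition. In the glass phase, the configurations at times $t_1$ and $t_2\ge 2t_1$ decorrelate exactly when $N(\log t_1)^{-\alpha}-N(\log t_2)^{-\alpha}$ diverges, and in this clock the two-time autocorrelation is asymptotically stationary. At higher temperatures they always decorrelate. This answers a question of Gheissari and Grant. The mechanism is chaos: once any diverging number of strong bonds has come loose, the whole system forgets its state. We also show that the equilibrium overlap has its transition exactly at the temperature predicted by Cizeau and Bouchaud, and that its absolute value fails to concentrate at every lower temperature.
\end{abstract}

\maketitle

\section{Introduction}

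Aging is the characteristic feature of spin glasses out of equilibrium. After a quench into the glass phase, the time that the system needs to forget its configuration grows with the time that it has already spent there. In the physics theory this is expressed by a change of clock: two-time quantities are not functions of $t_2-t_1$, but they become functions of $h(t_1)-h(t_2)$ for a suitable nonlinear $h$; see~\cite{Bou,CK}.

There are few spin glasses for which this has been proved. For times that do not grow with the system, aging is known for the spherical model with pair interactions~\cite{BDG}. On activated (exponentially long) timescales, most results concern dynamics which are a time change of simple random walk, in the random energy model~\cite{BBG}, in $p$-spin models~\cite{BBC} and in logarithmically correlated landscapes~\cite{CLMS}. For Metropolis dynamics, whose path depends on the landscape, activated aging is known in the random energy model~\cite{CW,Gay}. In all of these activated results the limit is that of Bouchaud's trap model.

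The L\'evy spin glass of Cizeau and Bouchaud~\cite{CB} is a mean-field Ising model with heavy-tailed pair couplings. Gheissari and Grant~\cite{GG} proved sharp metastability for its Glauber dynamics when the tail exponent is below one. They deduced that the autocorrelation between activated times $t$ and $st$ has a law $q$ that does not depend on $s>1$, so that aging is invisible in the usual scaling. They asked whether some other rescaling of time reveals it, and what $q$ is at low temperature. It was not known whether $q$ is ever nonzero.

In this paper we show that the model does age, we find its clock, and we determine the exact range of temperatures in which this happens. To our knowledge this is the first proof of activated aging for Glauber dynamics in a mean-field Ising spin glass with pair interactions.

\subsection{Aging and its clock}
Fix $\alpha\in(0,1)$ and $\beta>0$. For an edge $e=\{u,v\}$ of the complete graph on $[N]$ write $\sigma_e=\sigma_u\sigma_v$. The couplings $\J=(J_e)$ are i.i.d.\ with law
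\[
d\nu(x)=\frac{\alpha}{2N}|x|^{-1-\alpha}\one\{|x|\ge N^{-1/\alpha}\}\,dx\,,
\]
and the Gibbs measure on $\{\pm1\}^N$ is $\pi(\sigma)\propto\exp(\beta\sum_eJ_e\sigma_e)$. In the Glauber dynamics $X(t)$, each spin is resampled at rate one from its conditional law under $\pi$. We take $X(0)$ uniform. The overlap and the two-time autocorrelation are
\[
R(\sigma,\sigma')=\frac1N\sum_v\sigma_v\sigma'_v\,,\qquad C_N(t_1,t_2)=R(X(t_1),X(t_2))\,.
\]
The symbols $\p$ and $\E$ refer to all of the randomness, including $\J$. The critical inverse temperature and the clock are
\begin{equation}\label{eq:clock}
\beta_c=\Big(\alpha\int_0^\infty\frac{\tanh^2x}{x^{1+\alpha}}\,dx\Big)^{-1/\alpha}\,,\qquad
h(t)=\frac N2\Big(\frac{2\beta}{\log t}\Big)^{\alpha}\,.
\end{equation}
Up to a factor $1-1/N$, $h(t)$ is the expected number of bonds with $e^{2\beta|J_e|}>t$.

\begin{definition}
A sequence of times $t=t(N)$ is \emph{admissible} if $\liminf N^{-1}\log t>a_0$, and $\log t\ge N^\gamma$ for some $\gamma>\frac1{2\alpha}$ and all large $N$. Here $a_0=a_0(\alpha,\beta)$ is the constant fixed after Lemma~\ref{lem:rows}.
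\end{definition}

Thus $e^{aN^\gamma}$ is admissible for all $a>0$ and $\gamma>\max(1,\frac1{2\alpha})$, which includes all the timescales of~\cite{GG}. For $\alpha>1/2$, so is $e^{aN}$ with $a>a_0$. There is no upper restriction. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $t_1$ be admissible and let $t_2\ge2t_1$.
\begin{enumerate}
\item If $\beta\le\beta_c$, then $C_N(t_1,t_2)\to0$ in probability.
\item If $\beta>\beta_c$, then $C_N(t_1,t_2)\to0$ in probability if and only if $h(t_1)-h(t_2)\to\infty$.
\end{enumerate}
More precisely, for $\beta>\beta_c$ there are $c>0$ and a function $\psi$ with $\lim_{\theta\to\infty}\psi(\theta)=\psi(\infty)=0$, depending only on $\alpha,\beta$, such that if $h(t_1)-h(t_2)\to\theta\in[0,\infty]$, then
\begin{equation}\label{eq:main}
ce^{-\theta}\le\liminf_{N\to\infty}\E[C_N(t_1,t_2)^2]\le\limsup_{N\to\infty}\E[C_N(t_1,t_2)^2]\le\psi(\theta)\,.
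\end{equation}
\end{theorem}

Before equilibration, that is when $h(t_1)\to\infty$, a clock difference $\theta$ corresponds to
\begin{equation}\label{eq:window}
\log\frac{t_2}{t_1}=(1+o(1))\,\frac{2\theta}{\alpha(2\beta)^\alpha}\cdot\frac{(\log t_1)^{1+\alpha}}{N}\,.
\end{equation}
The right side diverges, which explains why the dependence on $s$ disappears in~\cite{GG}. The ratio of the memory time to the age itself grows with the age, a behavior known as super-aging. In the clock $h$, invariance under time translation is restored.

\begin{theorem}\label{thm:scaling}
Let $\beta>\beta_c$, and let $t_0$ be admissible with $h(t_0)\to\infty$. For $\theta\in\mathbb R$ define $t(\theta)$ by $h(t(\theta))=h(t_0)-\theta$. Every subsequence has a further subsequence along which, for all $\theta_1<\theta_2$,
\[
C_N\big(t(\theta_1),t(\theta_2)\big)\Longrightarrow Q_{\theta_2-\theta_1}\,.
\]
The laws $(Q_\theta)_{\theta>0}$ are $1$-Lipschitz in $\theta$ in total variation, none of them is $\delta_0$, and $Q_\theta\Rightarrow\delta_0$ as $\theta\to\infty$.
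\end{theorem}

\subsection{The overlap in a well and the spin glass transition}
We next describe the law from which the autocorrelation starts its decay. An edge $e$ is \emph{satisfied} by $\sigma$ if $J_e\sigma_e>0$.

\begin{definition}\label{def:well}
Let $\Lambda_t=\frac{\log t}{2\beta}$, let $E_t=\{e:|J_e|>\Lambda_t\}$, and let $V_t$ be the set of endpoints of these edges. For admissible $t$, the set $E_t$ is a matching with probability $1-o(1)$. In that case, draw $\tau$ uniformly among the assignments on $V_t$ that satisfy all of $E_t$, and put
\[
\mu_t=\pi(\,\cdot\mid\sigma=\tau\text{ on }V_t)\,.
\]
Otherwise put $\mu_t=\pi$. When two times are considered together, $\tau$ is drawn at the earlier one and used for both. Let $q_t$ be the overlap of two independent samples from $\mu_t$.
\end{definition}

The sets $\{\sigma=\tau\text{ on }V_t\}$ are the wells of~\cite{GG}, and the law of $q_t$ is their $q$. We allow $t=\infty$, for which $\mu_\infty=\pi$ and $q_\infty$ is the equilibrium overlap.

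\begin{theorem}\label{thm:overlap}
Let $t$ be admissible or infinite.
\begin{enumerate}
\item For every $\beta$, we have $\E[q_t^2]-\E[q_\infty^2]\to0$.
\item If $\beta\le\beta_c$, then $\E[q_t^2]\to0$.
\item If $\beta>\beta_c$, then $\liminf\E[q_t^2]>0$, and $\liminf\p(|q_t|\le\eps)>0$ for every $\eps>0$. In particular, $|q_t|$ does not converge to a constant along any subsequence.
\end{enumerate}
\end{theorem}

So at every admissible age the dynamics displays the equilibrium value of the spin glass order parameter, although it is confined to one of $2^{|E_t|}$ wells.

The value $\beta_c$ was predicted in~\cite{CB}, and Janzen, Engel and M\'ezard~\cite{JEM} argued that replica symmetry is broken throughout the low temperature phase. For $1<\alpha<2$, Chen, Kim and Sen~\cite{CKS1} proved that the equilibrium overlap vanishes for $\beta<\beta_c$ and does not vanish for large $\beta$. They posed the transition of the overlap for $\alpha\le1$ as an open problem, and Theorem~\ref{thm:overlap} locates it for $\alpha<1$. The vanishing of $q_t$ was shown in~\cite{GG} for $\beta$ below a percolation threshold $\beta_0<\beta_c$. See~\cite{GT} for the corresponding high temperature region of the Viana--Bray model.

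The loss of memory in Theorem~\ref{thm:main} is a form of chaos. Disorder chaos was proved by spectral methods in~\cite{Cha} for the Edwards--Anderson model, and in~\cite{CKS2} for diluted models and for the L\'evy model with $\alpha>1$. In the mean-field models, the bounds of~\cite{CKS2} require noise of strength $\gg1/\log N$ on every coupling. Here we need chaos under a perturbation of an arbitrarily slowly diverging number of spins, which is Theorem~\ref{thm:chaos}.

\begin{remark}
By the symmetry of $\nu$, the law of $C_N$ is the same for every initial condition that is independent of $\J$. We do not obtain a rate for $\psi$, and we do not show that $Q_\theta$ is independent of the subsequence. The constant $a_0$ is needed so that the weak bonds have time to equilibrate, and we make no claim about shorter times.
\end{remark}

\subsection{Proof ideas}
In Section~\ref{sec:well} we show that $X(t_1)$ and $X(t_2)$ are close to independent samples $\sigma\sim\mu_{t_1}$ and $\sigma'\sim\mu_{t_2}$. This extends the picture of~\cite{GG} to two different timescales. The two measures differ only in that the bonds of $D=E_{t_1}\setminus E_{t_2}$ have been \emph{released}, and $|D|$ is approximately Poisson with mean $h(t_1)-h(t_2)$. Two static questions remain.

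The first is whether there is anything to remember. If the overlap vanished, then correlations along short paths would be those of the Ising model on a tree with free boundary conditions. For $\beta>\beta_c$, these correlations produce a vector on which a certain quadratic form, the Bethe Hessian, is negative. But the random signs of the couplings make this form positive. This argument, in Section~\ref{sec:equilibrium}, applies at each fixed $\beta$. The use of local statistics in a spectral certificate comes from community detection~\cite{SKZ,BMR}.

The second question, treated in Section~\ref{sec:chaos}, is why a large but bounded number of releases destroys the overlap. We play two facts against each other.
\begin{enumerate}
\item The frozen values on $D$ act on $\mu_{t_1}$ as a random field that is independent of $\sigma'$. This forces $Y=R(\sigma,\sigma')$ to concentrate under $\mu_{t_1}$ near some value $y$. Hence $\la Y^4\ra-3\la Y^2\ra^2\approx-2y^4$, and this survives any bounded change of the Hamiltonian.
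\item The same fourth cumulant is averaged to nearly zero by a bounded random change of the Hamiltonian. To see this, expand the free energy in the signs of the couplings. The fourth cumulant is carried by vertices of degree at least four in the subgraphs indexing the expansion. These subgraphs have even degrees, and in a sparse random graph an even subgraph with many such vertices has linear size.
\end{enumerate}
Together these give $y\approx0$. No ultrametricity or formula for the free energy is used. The main theorems are deduced in Section~\ref{sec:aging}.

\section{Preliminary estimates on the couplings}\label{sec:prelim}

Constants $C$ may depend on $\alpha$ and $\beta$, and $N$ is always large. We write w.h.p.\ for ``with probability $1-o(1)$'', and use $O_\p$ and $o_\p$ for bounds in probability. For $x>0$ and $p=1,2$,
\begin{equation}\label{eq:tails}
N\p(|J_e|>x)\le x^{-\alpha},\qquad N\E\big[|J_e|^p;|J_e|\le x\big]\le Cx^{p-\alpha},\qquad N\E\Big[1\wedge\frac{|J_e|}x\Big]\le Cx^{-\alpha}.
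\end{equation}
By the last bound, the sum of $|J_e|$ over a given set of $O(N)$ edges is $O_\p(1)$, and the sum over a given set of $o(N)$ edges is $o_\p(1)$.

\subsection{Rows with a large entry}
Put
\[
m_v=\max_u|J_{uv}|\,,\qquad r_v=\sum_u|J_{uv}|-m_v\,,\qquad g=\log^2N\,.
\]

\begin{lemma}\label{lem:rows}
There is $A=A(\alpha)$ such that, if $\Lambda=\Lambda(N)\ge N^\gamma$ for some $\gamma>\frac1{2\alpha}$, then the following hold w.h.p.
\begin{enumerate}
\item The edges with $|J_e|>\Lambda$ form a matching on at most $\sqrt N/\log N$ vertices, and $\max_e|J_e|\le N^{2/\alpha}$.
\item Every $v$ with $m_v\ge\Lambda-g$ has $m_v-r_v\ge\Lambda+g$.
\item If also $\Lambda\ge AN$, then for all $0\le x\le\Lambda-g$,
\[
W(x):=\sum_{v:\,x\le m_v\le\Lambda}r_v\le\frac{\Lambda-x}6\,.
\]
\end{enumerate}
\end{lemma}

We set $a_0=2\beta A$, so that the whole lemma applies to $\Lambda=\Lambda_t$ for admissible $t$.

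\begin{proof}
We use repeatedly that $N\Lambda^{-2\alpha}\log\Lambda\to0$. The expected numbers of edges above $\Lambda$, of adjacent pairs of such edges, and of edges above $N^{2/\alpha}$ are at most $N\Lambda^{-\alpha}$, $N\Lambda^{-2\alpha}$ and $N^{-1}$. This gives (1).

For (2), fix $v$ and an edge $e\ni v$. The sum $r$ of the other absolute couplings at $v$ is independent of $J_e$. By~\eqref{eq:tails},
\[
\p\big(\Lambda-g\le|J_e|<\Lambda+g+r\big)\le\frac{C\Lambda^{-\alpha}}N\,\E\Big[1\wedge\frac{2g+r}\Lambda\Big]\le\frac{C\Lambda^{-2\alpha}}N\,.
\]
Now sum over the at most $N^2$ pairs $(v,e)$.

For (3), if $y\le\Lambda/2$, then
\[
\E W(\Lambda-y)\le N^3\,\p(\Lambda-y\le|J_e|\le\Lambda)\,\E\big[|J_e|;|J_e|\le\Lambda\big]\le CyN\Lambda^{-2\alpha}\,.
\]
By Markov's inequality, w.h.p.\ $W(\Lambda-y)\le y/12$ for all $y=2^{-i}\Lambda\ge g$ with $i\ge1$. By monotonicity this proves (3) for $x\ge\Lambda/2$. It remains to show that $W(0)\le\Lambda/12$ w.h.p.

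A bond of size $x$ at $v$ contributes to $r_v$ only if $v$ has a larger bond, which has probability at most $x^{-\alpha}$. Hence
\[
\E[r_v;m_v\le\Lambda]\le C+\int_1^\Lambda x^{-2\alpha}\,dx\,.
\]
If $\alpha\le1/2$, this gives $\E W(0)\le CN\Lambda^{1-2\alpha}\log\Lambda=o(\Lambda)$, and we may take $A=1$. If $\alpha>1/2$, it gives $\E r_v\le C_0(\alpha)$, and the same computation shows that bonds above $\log N$ contribute $o(N)$ to $\E\sum_vr_v$. The contribution of the remaining bonds to $\sum_vr_v$ changes by at most $2(|J_e|\wedge\log N)$ when $J_e$ is set to zero. By the Efron--Stein inequality its variance is at most $CN\log^2N$. So $\sum_vr_v\le(C_0+1)N$ w.h.p., and we take $A=12(C_0+1)$.
\end{proof}

\subsection{The pinned model}

\begin{definition}
Fix $B\subset[N]$ with $|B|\le\sqrt N/\log N$, an assignment $\tau\in\{\pm1\}^B$, and a level $\Lambda\in[\sqrt N,\infty]$. In the \emph{pinned model}, the spins on $B$ equal $\tau$ and the other vertices are \emph{free}. There are no couplings inside $B$, and the other couplings are i.i.d.\ with law $\nu$ conditioned on $|J_e|\le\Lambda$. We write $F$ for its log-partition function.
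\end{definition}

Given $\tau$ and given $E_t$ as in Lemma~\ref{lem:rows}(1), $\mu_t$ is the Gibbs measure of the pinned model with $B=V_t$ and $\Lambda=\Lambda_t$. The case $B=\emptyset$, $\Lambda=\infty$ gives $\pi$. The bounds~\eqref{eq:tails} still hold up to a factor $1+o(1)$. All of our estimates for the pinned model are uniform in $B,\tau,\Lambda$.

Let $\xi_e=\sign J_e$, and let $\p_\xi,\E_\xi$ denote probability and expectation over the signs, given the absolute values. Let $2\Delta_e$ be the maximum, over all choices of signs, of the change in $F$ caused by flipping $\xi_e$. Clearly $\Delta_e\le\beta|J_e|$. For the large bonds much more is true.

\begin{lemma}\label{lem:influence}
In the pinned model, $\sum_e\Delta_e^2=O_\p(N)$ and $\sum_{e:\,e\cap B\ne\emptyset}(\Delta_e+\Delta_e^2)=O_\p(|B|)$.
\end{lemma}

\begin{proof}
Fix $M$ with $\lambda:=2M^{-\alpha}\le1/2$, and call $e$ heavy if $|J_e|>M$. The expected number of heavy cycles is at most $2\lambda^3$. The expected number of heavy paths joining two vertices of $B$ is at most $|B|^2/N=o(1)$. Let $\mathcal G$ be the event that there are none of either.

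Let $K_v$ be the heavy component of $v$, and let $\ell_u$ be the sum of $|J_e|$ over the edges at $u$ that are not heavy. On $\mathcal G$, removing a heavy edge $e\ni v$ splits $K_v$ in two, and one of the parts avoids $B$. Flipping the signs of all edges leaving this part does not change $F$, and $e$ is the only heavy edge among them. Therefore $\Delta_e\le\beta\sum_{u\in K_v}\ell_u$, and
\[
\sum_{e\ni v}\Delta_e\le\beta|K_v|\sum_{u\in K_v}\ell_u\,.
\]
Given the heavy graph, each $\ell_u$ has second moment at most $C_M$. By comparison with a subcritical branching process, $\E|K_v|^4\le C$. Hence $\E[\one_{\mathcal G}(\sum_{e\ni v}\Delta_e)^2]\le C_M$ for every $v$. Both claims follow from Markov's inequality, since $\limsup\p(\mathcal G^c)\to0$ as $M\to\infty$.
\end{proof}

The next fact about sparse random graphs is standard. We write $V(S)$ for the set of endpoints of an edge set $S$.

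\begin{lemma}\label{lem:sparse}
For all $\eta,\eps>0$ there is $\delta>0$ such that, w.h.p., every set $S$ of at most $\delta N$ edges with $|J_e|\ge\eta$ satisfies $|S|-|V(S)|\le\eps|S|$.
\end{lemma}

\begin{proof}
Let $d=2\eta^{-\alpha}$. If the claim fails, then some $s\le2\delta N$ vertices span at least $(1+\eps)s$ such edges. For small $\delta$, this has probability at most
\[
\sum_{1\le s\le2\delta N}\Big(\frac{eN}s\Big)^s\Big(\frac{eds}{2N}\Big)^{(1+\eps)s}\le\sum_{1\le s\le2\delta N}\big(C_{\eta,\eps}(s/N)^\eps\big)^s=o(1)\,.\qedhere
\]
\end{proof}

Lemmas~\ref{lem:influence} and~\ref{lem:sparse} hold, with the same proofs, if one more free vertex is added to the model.

\section{Equilibration inside a well}\label{sec:well}

We first bound the relaxation time in a well. We use canonical paths along an ordering of the vertices, as in~\cite{BKMP}, with the vertices ordered by their largest bond. This replaces the block dynamics of~\cite{GG}.

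\begin{lemma}\label{lem:gap}
Let $t$ be admissible, and assume the conclusions of Lemma~\ref{lem:rows} with $\Lambda=\Lambda_t$. For any fixed spins on $V_t$, the Glauber dynamics on the remaining vertices has $\gap^{-1}\le4Nte^{-\beta g}$.
\end{lemma}

\begin{proof}
Let $\mu$ be its stationary measure. List the remaining vertices as $u_1,u_2,\dots$ with $m_{u_i}$ nonincreasing, and join any two configurations by changing their spins in this order. Consider a step $z\to z'$ that flips $u_i$. The pairs whose path uses this step have $\mu\otimes\mu$-mass $\mu(z_{\ge i})\mu(z'_{\le i})$, where these denote marginals. The inverse conductance of the step is $\mu(z)^{-1}+\mu(z')^{-1}$. Since $\mu(z'_{\le i})\le\mu(z_{\le i-1})$ and $\mu(z_{\ge i})\le\mu(z'_{>i})$, the canonical paths bound gives
\[
\gap^{-1}\le2N\max_i\rho_i(\mu)\,,\qquad\rho_i(\mu)=\max_z\frac{\mu(z_{\le i})\mu(z_{>i})}{\mu(z)}\,,\qquad \rho_0=1\,.
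\]

Fix $i\ge1$ and let $x=m_{u_i}$. By Lemma~\ref{lem:rows}(2), $x<\Lambda-g$. For each $j\le i$, delete all bonds at $u_j$ except its largest, and let $\mu'$ be the resulting measure. The deleted bonds have total size at most $W(x)$, so $\rho_i(\mu)\le e^{6\beta W(x)}\rho_i(\mu')$.

If a bond $e=\{u_j,u_k\}$ with $j\le i<k$ survives, then $x\le m_{u_j}=|J_e|\le m_{u_k}\le x$. The absolute couplings are a.s.\ distinct, so $e$ is the largest bond at $u_i$, and $u_i$ has no other surviving bond. Thus either the two sides of the cut are independent under $\mu'$, or $u_i$ is a leaf attached to $u_k$ and
\[
\mu'(z)\ge\tfrac12e^{-2\beta x}\mu'(z_{<i})\mu'(z_{>i})\,.
\]
In both cases $\rho_i(\mu')\le2e^{2\beta x}$. By Lemma~\ref{lem:rows}(3), $\rho_i(\mu)\le2e^{2\beta x+\beta(\Lambda-x)}\le2te^{-\beta g}$.
\end{proof}

\begin{proposition}\label{prop:samples}
Let $t_1$ be admissible and $t_2\ge2t_1$. Given $\J$ and $\tau$, draw $\sigma\sim\mu_{t_1}$ and $\sigma'\sim\mu_{t_2}$ independently. Then $(\J,X(t_1),X(t_2))$ and $(\J,\sigma,\sigma')$ are within total-variation distance $o(1)$.
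\end{proposition}

\begin{proof}
Fix $\J$ satisfying Lemma~\ref{lem:rows} at both levels $\Lambda_{t_1}$ and $\Lambda_{t_2}$. We begin as in~\cite[Lemma 4.1]{GG}. On each $e\in E_{t_1}$, let $\tau$ be the satisfying assignment that agrees with $X(0)$ at the endpoint whose first update comes later. This $\tau$ has the law required in Definition~\ref{def:well}. W.h.p.\ every vertex is updated before time $t_1/2$, and then $\tau$ is determined by that time.

Whatever the past, an update at an endpoint $v$ of $e\in E_{t_i}$ leaves $e$ unsatisfied with probability at most $e^{-2\beta(m_v-r_v)}\le e^{-2\beta g}/t_i$. The expected number of such updates before time $t_i$ is at most $Ne^{-2\beta g}=o(1)$. Hence w.h.p., for $i=1,2$, we have $X(s)=\tau$ on $V_{t_i}$ for all $s\in[t_1/2,t_i]$.

On this event, $X$ agrees during $[t_i/2,t_i]$ with the chain that starts from $X(t_i/2)$, uses the same updates, and ignores those on $V_{t_i}$. By Lemma~\ref{lem:rows}(1), the stationary measure of that chain gives each state mass at least $e^{-N^C}$. By Lemma~\ref{lem:gap}, given the past up to $t_i/2$, its law at time $t_i$ is within
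\[
\exp\big(N^C-e^{\beta g}/(8N)\big)=o(1)
\]
of stationarity. Apply this for $i=1$ and then for $i=2$, using $t_1\le t_2/2$.
\end{proof}

\section{The equilibrium overlap}\label{sec:equilibrium}

In the first two subsections $\la\cdot\ra$ is the average over independent samples from $\pi$, and $R$ is the overlap of two of them. Put $w_e=\tanh(\beta J_e)$. By~\eqref{eq:clock}, $N\E w_e^2$ increases to $(\beta/\beta_c)^\alpha$.

\subsection{High temperature}
We use the second moment method, as in~\cite{GT,CKS1}. Lemma~\ref{lem:influence} supplies the concentration that it requires.

\begin{proposition}\label{prop:high}
If $\beta\le\beta_c$, then $\E\la R^2\ra\to0$.
\end{proposition}

\begin{proof}
Let $Z=2^{-N}\sum_\sigma\prod_e(1+w_e\sigma_e)$, so that $\E_\xi Z=1$. If $R(\sigma,\sigma')=r$, then
\[
\E\prod_e(1+w_e\sigma_e)(1+w_e\sigma'_e)=\prod_e\big(1+\sigma_e\sigma'_e\E w_e^2\big)\le e^{Nr^2/2}\,.
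\]
The fraction of pairs with overlap $r$ is at most $e^{-N(r^2/2+r^4/12)}$. So for all $x\ge0$,
\begin{equation}\label{eq:second}
\E\big[Z^2\la\one\{|R|\ge x\}\ra\big]\le(N+1)e^{-Nx^4/12}\,.
\end{equation}
By the case $x=0$ and Lemma~\ref{lem:influence}, w.h.p.\ $\E_\xi Z^2\le N^2$ and $\sum_e\Delta_e^2\le N\log N$. On this event the Paley--Zygmund inequality gives $\p_\xi(Z\ge1/2)\ge1/(4N^2)$. Since $F-\log Z$ does not depend on the signs, McDiarmid's inequality gives
\[
\p_\xi\big(|\log Z-\E_\xi\log Z|\ge N^{2/3}\big)\le2e^{-N^{1/3}/(2\log N)}\,.
\]
Together these show that $\log Z\ge-3N^{2/3}$ w.h.p. Now use~\eqref{eq:second} with any fixed $x>0$.
\end{proof}

\subsection{Low temperature}
Let $\beta>\beta_c$. Choose $0<\eta<M$ so that
\[
\kappa:=\alpha\int_\eta^M\frac{\tanh^2(\beta x)}{x^{1+\alpha}}\,dx>1\,,
\]
and let $\Gamma$ be the graph of edges with $\eta\le|J_e|\le M$. This is an Erd\H os--R\'enyi graph with edge probability $d/N$, where $d=\eta^{-\alpha}-M^{-\alpha}$. Its weights $w_e$ are i.i.d.\ copies of a symmetric variable $w$ with $d\,\E w^2=\kappa$ and with $|w|$ bounded away from $0$ and $1$. For $z\in[0,1]$ and $f\in\mathbb R^N$, the Bethe Hessian is the quadratic form
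\[
\mathcal H_z(f)=\sum_vf_v^2+\sum_{\{u,v\}\in\Gamma}b(zw_{uv};f_u,f_v)\,,\qquad b(\omega;x,x')=\frac{\omega^2(x^2+x'^2)-2\omega xx'}{1-\omega^2}\,.
\]
The following lemma is proved by standard methods in Appendix~\ref{app:bethe}.

\begin{lemma}\label{lem:bethe}
For each $0\le z<\kappa^{-1/2}$, the form $\mathcal H_z$ is positive definite w.h.p.
\end{lemma}

\begin{proposition}\label{prop:low}
If $\beta>\beta_c$, then $\liminf\E\la R^2\ra>0$.
\end{proposition}

\begin{proof}
Suppose that $\E\la R^2\ra\to0$ along a subsequence, and work along it. Paths below are self-avoiding, and $w_P=\prod_{e\in P}w_e$.

\smallskip
\emph{Step 1: correlations along paths.} Fix $r\ge1$ and a path $P=(v_0,\dots,v_r)$ in the complete graph. For every nonempty set $I$ of its vertices of even size, exchangeability gives
\[
\E\Big\la\prod_{v\in I}\sigma_v\Big\ra^2=\E\la R^{|I|}\ra+o(1)\to0\,.
\]
So the law of $(\sigma_e)_{e\in P}$ under $\pi$ tends in probability to the uniform law. The same holds for the measure $\pi^P$ in which the couplings on $P$ are set to zero, because these couplings are $o_\p(1)$.

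Now $\pi^P$ is independent of the couplings on $P$, and $\pi$ is $\pi^P$ tilted by $\prod_{e\in P}(1+w_e\sigma_e)$. Hence, conditionally on $P\subset\Gamma$, we have $\la\sigma_{v_0}\sigma_{v_r}\ra-w_P\to0$ in probability. The expected number of paths of length $r$ in $\Gamma$ is $O(N)$, so
\begin{equation}\label{eq:paths}
\E\sum_{P\subset\Gamma,\ |P|=r}\big|\la\sigma_{v_0}\sigma_{v_r}\ra-w_P\big|=o(N)\,.
\end{equation}

\smallskip
\emph{Step 2: passing to the tree.} For $L\ge1$ define
\[
f^L_v=\kappa^{-L}\sum_{P}w_P\,\sigma_{\mathrm{end}(P)}\,,
\]
where $P$ ranges over the paths of length $L$ in $\Gamma$ that start at $v$. Then $N^{-1}\E\la\mathcal H_z(f^L)\ra$ is the expected Gibbs average of
\begin{equation}\label{eq:local}
(f_o^L)^2+\frac12\sum_{v\sim o}b(zw_{ov};f_o^L,f_v^L)
\end{equation}
at a uniformly chosen vertex $o$. This is a quadratic form in the spins of the $(L+1)$-ball around $o$. It is bounded by a power of the size of the ball, and that size has bounded moments of all orders. By~\eqref{eq:paths} and Cauchy--Schwarz, for each $\eps>0$ the ball w.h.p.\ contains no path of length at most $2L+2$ whose term in~\eqref{eq:paths} exceeds $\eps$.

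Consider a Galton--Watson tree with root $o$, Poisson$(d)$ offspring and i.i.d.\ weights distributed as $w$. Give it spins such that, given the weights, the $\sigma_e$ are independent with means $w_e$. By the previous paragraph and the local convergence of $\Gamma$ to this tree, $N^{-1}\E\la\mathcal H_z(f^L)\ra$ converges to the expectation $\Phi_L(z)$ of~\eqref{eq:local} on the tree. Since $N^{-1}\la\mathcal H_z(f^L)\ra$ is bounded in $L^2$, Lemma~\ref{lem:bethe} gives $\Phi_L(z)\ge0$ for $z<\kappa^{-1/2}$.

\smallskip
\emph{Step 3: a negative direction.} On the tree the variables $w_e\sigma_e$ are i.i.d., and their first and second moments both equal $\kappa/d$. Therefore
\[
\sigma_of_o^L=\kappa^{-L}\sum_P\prod_{e\in P}w_e\sigma_e
\]
is a martingale of mean one, the Kesten--Stigum martingale~\cite{KS}. Its $L$th increment has variance $\kappa^{-L}$, so it converges in $L^2$.

By the Mecke formula, an expected sum over $v\sim o$ equals $d$ times an expectation for a single edge $\{o,v\}$ with independent Galton--Watson trees attached at its two ends. Let $\sigma_vy_v$ and $\sigma_oy_v'$ be the martingale limits in the trees attached at $v$ and at $o$, respectively. Put $\omega=w_{ov}/\kappa$. The limits of $f^L_o$ and $f^L_v$ satisfy
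\[
f_o=y_v'+\omega y_v\,,\qquad f_v=y_v+\omega y'_v\,,\qquad f_o=\sum_{v\sim o}\frac{w_{ov}}\kappa\,y_v\,.
\]
By $L^2$ convergence, $\Phi_L(z)$ tends to the expectation $\Phi(z)$ of~\eqref{eq:local} with $f$ in place of $f^L$. The function $\Phi$ is smooth, and it is nonnegative on $[0,\kappa^{-1/2})$. From the first two identities above,
\[
b(\omega;f_o,f_v)=-\omega(f_oy_v+f_vy_v')\,,\qquad(\partial_\omega b)(\omega;f_o,f_v)=-2y_vy_v'\,.
\]
Using the symmetry between the two ends of the edge, and then the third identity,
\[
\Phi(1/\kappa)=\E\Big[f_o^2-f_o\sum_{v\sim o}\frac{w_{ov}}\kappa y_v\Big]=0\,.
\]
The two martingale limits and $w_{ov}\sigma_o\sigma_v$ are independent, so
\[
\Phi'(1/\kappa)=-d\,\E[w_{ov}y_vy_v']=-d\,\E[w_{ov}\sigma_o\sigma_v]=-\kappa\,.
\]
Thus $\Phi$ is negative just to the right of $1/\kappa$. As $1/\kappa<\kappa^{-1/2}$, this is a contradiction.
\end{proof}

\subsection{From equilibrium to a well}
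Restricting to a well costs $o(\sqrt N)$ in free energy. A convexity argument in the spirit of Aizenman and Wehr~\cite{AW} shows that this is too little to change the order parameter.

\begin{proposition}\label{prop:plateau}
For every $\beta$ and every admissible $t$, we have $\E[q_t^2]-\E[q_\infty^2]\to0$.
\end{proposition}

\begin{proof}
Fix $\eta\in(0,1)$ and a smooth odd function $\chi\not\equiv0$, supported on $\{\eta\le|x|\le2\eta\}$, with $x\chi(x)\ge0$. Put $J_e^s=J_e+s\chi(J_e)$. Let $G(s)$ be the log-partition function for $\J^s$, and let $G_\tau(s)\le G(s)$ be the one restricted to the support of $\mu_t$. Both are convex in $s$. Their derivatives are bounded by $\sum_e|\chi(J_e)|$, which is $O(N)$ in $L^2$.

Let $u=(N\log N)^{-1/2}$. The density of $J_e^{\pm u}$ with respect to $\nu$ is $1+O(u)$ on a set of mass $O(1/N)$, and is $1$ elsewhere. Hence $\J^{\pm u}$ has relative entropy $O(Nu^2)=o(1)$ with respect to $\J$. In the formula $G'(s)=\sum_e\chi(J_e)\la\sigma_e\ra_{\J^s}$ at $s=\pm u$, replacing $\chi(J_e)$ by $\chi(J_e^s)$ costs $O(Nu)$ in expectation. It follows that
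\begin{equation}\label{eq:nokink}
\E G'(\pm u)=\E G'(0)+o(N)\,.
\end{equation}

Changing the spins on $B=V_t$ amounts to changing the signs of edges that meet $B$. Since $\tau$ satisfies all of $E_t$, Lemma~\ref{lem:influence} gives
\[
0\le G(0)-G_\tau(0)\le|B|\log2+2\sum_{|e\cap B|=1}\Delta_e+2\beta\sum_{e\subset B,\ e\notin E_t}|J_e|=o_\p(Nu)\,.
\]
By convexity, $G'(-u)-o_\p(N)\le G_\tau'(0)\le G'(u)+o_\p(N)$. With~\eqref{eq:nokink} and the $L^2$ bound, this gives $\E G_\tau'(0)=\E G'(0)+o(N)$.

Finally, under either $\pi$ or $\mu_t$, let $e$ have free endpoints and let $m$ be the mean of $\sigma_e$ when $J_e$ is set to zero. Then $\la\sigma_e\ra=m+\beta J_e(1-m^2)+O(J_e^2)$, and $m$ is independent of $J_e$ (given $E_t$, in the case of $\mu_t$). By exchangeability, $\E m^2$ is the second moment of the overlap up to $o(1)$. Edges meeting $B$ contribute $o(N)$. So with $c_\chi=\frac\beta2N\E[J_e\chi(J_e)]$, which is positive and independent of $N$,
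\[
\frac{\E G'(0)}N=c_\chi\big(1-\E[q_\infty^2]+O(\eta)\big)+o(1)\,,\qquad\frac{\E G_\tau'(0)}N=c_\chi\big(1-\E[q_t^2]+O(\eta)\big)+o(1)\,.
\]
The constants in $O(\eta)$ depend only on $\beta$. Let $N\to\infty$ and then $\eta\to0$.
\end{proof}

\section{Chaos under the release of bonds}\label{sec:chaos}

In this section we take $t_1\le t_2\le\infty$ with $\Lambda_{t_1}\ge\sqrt N$, and we condition on $E_{t_1}$ and $E_{t_2}$. We assume that $E_{t_1}$ is a matching and that $B=V_{t_1}$ has at most $\sqrt N/\log N$ vertices. Let $D=E_{t_1}\setminus E_{t_2}$. We write $\la\cdot\ra$ for the average under $\mu_{t_1}$, and ``free'' means outside $B$. Given $\J$ and $\tau$, draw $\sigma'\sim\mu_{t_2}$ and set $Y(\sigma)=R(\sigma,\sigma')$.

\begin{theorem}\label{thm:chaos}
For every $\beta>0$,
\[
\varphi(k):=\limsup_{N\to\infty}\ \sup\ \E\la Y^2\ra\longrightarrow0\qquad\text{as }k\to\infty\,,
\]
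where the supremum is over all $t_1,t_2,E_{t_1},E_{t_2}$ as above with $|D|\ge k$.
\end{theorem}

\subsection{Noise sensitivity of the fourth cumulant}
Let $T_j$ denote the average over the noise that resamples each sign $\xi_e$, $e\not\subset B$, independently with probability $j/N$. Put
\[
U_{abcd}=\la\sigma_a\sigma_b\sigma_c\sigma_d\ra-\la\sigma_a\sigma_b\ra\la\sigma_c\sigma_d\ra-\la\sigma_a\sigma_c\ra\la\sigma_b\sigma_d\ra-\la\sigma_a\sigma_d\ra\la\sigma_b\sigma_c\ra\,.
\]

\begin{proposition}\label{prop:cumulant}
In the pinned model, for distinct free vertices $a,b,c,d$,
\[
\lim_{j\to\infty}\limsup_{N\to\infty}\E\big[(T_jU_{abcd})^2\big]=0\,.
\]
\end{proposition}

\begin{proof}
Add a free vertex $*$ whose couplings have the same law as the others, and let $F$ be the log-partition function of the enlarged model. Given the absolute values of the couplings, expand
\[
F=\sum_S\widehat F(S)\,\xi_S\,,\qquad\xi_S=\prod_{e\in S}\xi_e\,.
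\]
We have $T_j\xi_S=(1-j/N)^{|S|}\xi_S$ and $\sum_{S\ni e}\widehat F(S)^2\le\Delta_e^2$. Flipping all signs at a free vertex leaves $F$ unchanged. So $\widehat F(S)=0$ unless every free vertex has even degree in $S$; parity constraints of this kind are also the starting point of~\cite{Cha,CKS2}.

Fix $x\in(0,1)$. A \emph{star} $P$ is a set of four edges joining a free vertex, its center, to four other free vertices. Call it \emph{good} if $\beta|J_e|\in[x,2x]$ for each $e\in P$, and the remaining $\beta|J_e|$ at its center sum to at most $x^6$. Each vertex is the center of at most one good star. Let
\[
\partial_PF=\sum_{S\supset P}\widehat F(S)\,\xi_{S\setminus P}\,,
\]
which is the average of $\xi_PF$ over the four signs on $P$, and define
\[
\Sigma_j=\frac1N\sum_{P\text{ good}}\E_\xi\big[(T_j\partial_PF)^2\big]\,.
\]
For a good star $|\partial_PF|\le2x$, so $\Sigma_j$ is bounded by a constant.

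\smallskip
\emph{Step 1: $\lim_j\limsup_N\E\Sigma_j=0$.} Let $0<\eta\le x/\beta$ and $\eps>0$. Take $\delta$ from Lemma~\ref{lem:sparse} and assume its conclusion. Call an edge strong if both of its endpoints are free and $|J_e|\ge\eta$, and weak otherwise. Split a set $S$ with $\widehat F(S)\ne0$ into its strong and weak edges, $S^+$ and $S^-$. Let $n(S)$ be the number of good stars contained in $S$.

The center of each such star has degree at least four in $S^+$. By parity, every vertex of degree one in $S^+$ lies on an edge of $S^-$. Therefore
\[
n(S)-2|S^-|\le\sum_{v\in V(S^+)}\big(\deg_{S^+}(v)-2\big)=2\big(|S^+|-|V(S^+)|\big)\,.
\]
If $|S|\le\delta N$, this gives $n(S)\le2\eps|S|+2|S^-|$. If $|S|>\delta N$, we use $n(S)\le|S|$ and $(1-j/N)^{2|S|}\le e^{-2j\delta}$. For large $N$ we obtain
\[
\Sigma_j\le\frac2N\sum_S(1-j/N)^{2|S|}\,n(S)\widehat F(S)^2\le\frac{4\eps+2e^{-2j\delta}}N\sum_e\Delta_e^2+\frac4N\sum_{e\text{ weak}}\Delta_e^2\,.
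\]
In the last term, the edges meeting $B$ contribute $o_\p(1)$ by Lemma~\ref{lem:influence}, and the edges with $|J_e|<\eta$ contribute at most $C\eta^{2-\alpha}$ in expectation. Also $N^{-1}\sum_e\Delta_e^2=O_\p(1)$. Choose $\eta$ and $\eps$ small, and then $j$ large. Since $\Sigma_j$ is bounded, the claim follows.

\smallskip
\emph{Step 2: extracting the cumulant.} The probability that $*$ is the center of a good star is bounded below by a positive constant depending on $x$. Indeed, choose $\eta'$ so small that the couplings at $*$ below $\eta'$ have expected total size at most $x^6/(4\beta)$. With probability bounded below, exactly four couplings at $*$ exceed $\eta'$, and they go to free vertices and lie in the required range. Given this, Markov's inequality applies to the rest.

Let $P$ be the star with center $*$ and leaves $a,b,c,d$. By Step 1 and the exchangeability of the free vertices,
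\begin{equation}\label{eq:onestar}
\lim_{j\to\infty}\limsup_{N\to\infty}\E\big[(T_j\partial_PF)^2\mid P\text{ good}\big]=0\,.
\end{equation}
Suppose that $P$ is good, and put $H=\beta\sum_{v\in\{a,b,c,d\}}J_{*v}\sigma_v$. Let $F_0$ and $\la\cdot\ra$ refer to the model without $*$. Uniformly in all signs,
\[
F=F_0+\log\la2\cosh H\ra+O(x^6)=F_0+\log2+\frac{\la H^2\ra}2+\frac{\la H^4\ra-3\la H^2\ra^2}{24}+O(x^6)\,.
\]
Taking the coefficient of $\xi_P$ gives $\partial_PF=U_{abcd}\prod_{e\in P}\beta|J_e|+O(x^6)$. Hence
\[
|T_jU_{abcd}|\le x^{-4}|T_j\partial_PF|+Cx^2\,.
\]
The left side does not depend on the couplings at $*$. By~\eqref{eq:onestar}, $\limsup_j\limsup_N\E[(T_jU_{abcd})^2]\le Cx^4$. Let $x\to0$.
\end{proof}

\subsection{Concentration of the two-time overlap}
The next step is a discrete version of the fact that a Gaussian random field makes overlaps concentrate around their Gibbs averages; see~\cite{CP}. The random field is supplied by the released bonds.

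\begin{proposition}\label{prop:concentration}
For every $\eps>0$ there is $k$ such that $\E\la(Y-\la Y\ra)^2\ra\le\eps$ whenever $|D|\ge k$ and $N$ is large.
\end{proposition}

\begin{proof}
Fix a small $x>0$ and let $n=\lceil x^{-4}\rceil$. Call $e=\{u,v\}\in D$, with $u<v$, a \emph{probe} if there is a free vertex $i$ with $\beta|J_{ui}|\in[x,x+x^2]$, and the remaining $\beta|J|$ between $e$ and the free vertices sum to at most $x^2$. These events are independent for different $e$. As for good stars, their probability is bounded below in terms of $x$. So for $k$ large there are at least $n$ probes with probability at least $1-x$.

Condition on the set of probes, and suppose that there are at least $n$. Let $e_1,\dots,e_n$ be the first $n$, with associated vertices $u_l$ and $i_l$. Put
\[
Y_n(\sigma)=\frac1n\sum_{l\le n}\sigma'_{i_l}\sigma_{i_l}\,,\qquad\zeta_l=\tau_{u_l}\sign J_{u_li_l}\,.
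\]

\smallskip
\emph{$Y_n$ concentrates.} The measure $\mu_{t_2}$ does not depend on the values of $\tau$ on $D$. Hence, given $\J$, $\sigma'$ and the values of $\tau$ off $e_1,\dots,e_n$, the $\zeta_l$ are independent uniform signs. On the free spins,
\[
\mu_{t_1}(\sigma)\propto\mu^0(\sigma)\exp\Big(\sum_{l\le n}\zeta_lH_l(\sigma)\Big)\,,\qquad|H_l(\sigma)-x\sigma_{i_l}|\le2x^2\,,
\]
where $\mu^0$ and $H_l$ do not depend on $\zeta$. Regard $\la Y_n\ra$ as a function of $\zeta\in[-1,1]^n$. Its first derivative in $\zeta_l$ is the Gibbs covariance $\Cov(Y_n,H_l)$, and its second derivative is $O(x^2)$. Therefore
\[
\E_\zeta\big[\zeta_l\la Y_n\ra\big]=x\,\E_\zeta\Cov(Y_n,\sigma_{i_l})+O(x^2)\,.
\]
Multiply by $\sigma'_{i_l}$ and sum over $l$. Since $|Y_n|\le1$,
\[
xn\,\E_\zeta\big\la(Y_n-\la Y_n\ra)^2\big\ra\le\E_\zeta\Big|\sum_{l\le n}\zeta_l\sigma'_{i_l}\Big|+Cnx^2\le\sqrt n+Cnx^2\,.
\]
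By the choice of $n$, this gives $\E\la(Y_n-\la Y_n\ra)^2\ra\le Cx$.

\smallskip
\emph{$Y_n$ is close to $Y$.} Let $\bar Y$ be the average of $\sigma_v\sigma_v'$ over the free vertices, so that $Y-\bar Y=o(1)$. Let $\mathsf m$ be the measure obtained from $\mu_{t_1}\otimes\mu_{t_2}$ by deleting, in both factors, the couplings between $e_1,\dots,e_n$ and the free vertices. The deleted $\beta|J|$ sum to at most $3nx$, so $\mu_{t_1}\otimes\mu_{t_2}\le e^{12nx}\mathsf m$. The vertices $i_l$ are i.i.d.\ uniform free vertices, independent of $\mathsf m$. By Hoeffding's inequality,
\[
\E\big\la\one\{|Y_n-\bar Y|>5\sqrt x\}\big\ra\le e^{12nx}\cdot2e^{-25nx/2}\le Cx\,.
\]
Altogether $\E\la(Y-\la Y\ra)^2\ra\le Cx+o(1)$, and $x$ was arbitrary.
\end{proof}

\subsection{Combining the two estimates}

\begin{proof}[Proof of Theorem~\ref{thm:chaos}]
Let $y=\la Y\ra$. Fix $j$ and apply the noise defining $T_j$ to the couplings in $\mu_{t_1}$, keeping $\tau$ and $\sigma'$ fixed. Write $\la\cdot\ra_\sim$ and $\widetilde U$ for the perturbed average and cumulant. Let $\Xi$ be the sum of $|J_e|$ over the resampled edges. By~\eqref{eq:tails}, $\p(\Xi>L)\le CjL^{-\alpha}$. The perturbed measure has density at most $e^{4\beta\Xi}$ with respect to $\mu_{t_1}$, so for every $L$,
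\begin{equation}\label{eq:stable}
\E\la|Y-y|\ra_\sim\le e^{4\beta L}\,\E\la|Y-y|\ra+CjL^{-\alpha}\,.
\end{equation}
On the other hand,
\[
\frac1{N^4}\sum_{a,b,c,d}\sigma'_a\sigma'_b\sigma'_c\sigma'_d\,\widetilde U_{abcd}=\la Y^4\ra_\sim-3\la Y^2\ra_\sim^2\,,
\]
and the right side is within $16\la|Y-y|\ra_\sim$ of $-2y^4$. Neither $\sigma'$ nor $y$ depends on the noise. Averaging first over the noise, we get
\[
2\,\E y^4\le\frac1{N^4}\sum_{a,b,c,d}\E|T_jU_{abcd}|+16\,\E\la|Y-y|\ra_\sim\,.
\]
All but $o(N^4)$ of the quadruples consist of distinct free vertices. By Proposition~\ref{prop:cumulant}, we may choose $j$ so that the first term is small for large $N$. By~\eqref{eq:stable} and Proposition~\ref{prop:concentration}, we may then choose $L$, and finally $k$, so that the second term is small. Since $\E\la Y^2\ra=\E y^2+\E\la(Y-y)^2\ra$, the theorem follows.
\end{proof}

\section{Aging of Glauber dynamics}\label{sec:aging}

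We now remove the conditioning on $E_{t_1}$ and $E_{t_2}$. As before, $\sigma\sim\mu_{t_1}$ and $\sigma'\sim\mu_{t_2}$ are independent given $\J$ and $\tau$. The number $|D|$ of released bonds is binomial with mean $(1-1/N)(h(t_1)-h(t_2))$. Define $\psi(\theta)=\E\varphi(\mathrm{Poisson}(\theta))$ and $\psi(\infty)=0$. By Theorem~\ref{thm:chaos}, $\psi(\theta)\to0$ as $\theta\to\infty$. If $\Lambda_{t_1}\ge N^\gamma$ for some $\gamma>\frac1{2\alpha}$ and $h(t_1)-h(t_2)\to\theta\in[0,\infty]$, then Lemma~\ref{lem:rows}(1) and Theorem~\ref{thm:chaos} give
\begin{equation}\label{eq:upper}
\limsup_{N\to\infty}\E[R(\sigma,\sigma')^2]\le\psi(\theta)\,.
\end{equation}

\subsection{The aging transition}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Proposition~\ref{prop:samples}, we may replace $C_N(t_1,t_2)$ by $R(\sigma,\sigma')$. By Cauchy--Schwarz,
\[
\E[R(\sigma,\sigma')^2]=\frac1{N^2}\sum_{u,v}\E\big[\mu_{t_1}(\sigma_u\sigma_v)\,\mu_{t_2}(\sigma_u\sigma_v)\big]\le\E[q_{t_1}^2]^{1/2}\,.
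\]
For $\beta\le\beta_c$ this tends to zero by Propositions~\ref{prop:high} and~\ref{prop:plateau}, which proves (1).

Let $\beta>\beta_c$. The upper bound in~\eqref{eq:main} is~\eqref{eq:upper}. For the lower bound, let $\theta<\infty$. Averaging $\mu_{t_1}$ over the $2^{|D|}$ values of $\tau$ on $D$ gives a measure that is at least
\[
2^{-|D|}\,\mu_{t_2}(\sigma)\,\one\{\sigma\text{ satisfies all of }D\}\,.
\]
By Lemma~\ref{lem:rows}(2), w.h.p.\ the indicator vanishes with $\mu_{t_2}$-probability at most $N/t_1=o(1)$. Let $\Psi\in[0,1]$ be the mean of $R^2$ under $\mu_{t_2}\otimes\mu_{t_2}$. By Cauchy--Schwarz,
\[
\E[R(\sigma,\sigma')^2]+o(1)\ge\E\big[2^{-|D|}\Psi\big]\ge\frac{(\E\Psi)^2}{\E[2^{|D|}]}\ge\E[q_{t_2}^2]^2\,e^{-(h(t_1)-h(t_2))}\,.
\]
So the lower bound holds with $c=(\liminf\E[q_\infty^2])^2$, by Proposition~\ref{prop:plateau}, and $c>0$ by Proposition~\ref{prop:low}. Both bounds hold equally along subsequences, and (2) follows.
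\end{proof}

\subsection{Stationarity in the clock}

\begin{proof}[Proof of Theorem~\ref{thm:scaling}]
Each $t(\theta)$ is admissible, and $t(\theta_2)/t(\theta_1)\to\infty$ for $\theta_1<\theta_2$ by~\eqref{eq:window}. By Proposition~\ref{prop:samples}, it suffices to study the law $P_N(\theta_1,\theta_2)$ of $R(\sigma,\sigma')$ for $t_i=t(\theta_i)$. We first show that, in total variation,
\begin{equation}\label{eq:shift}
P_N(\theta_1,\theta_2)=P_N(0,\theta_2-\theta_1)+o(1)\,.
\end{equation}

Write $h_0=h(t_0)$ and define $t_*$ by $h(t_*)=2h_0$. We may draw $\tau$ on all of $V_{t_*}$. By Lemma~\ref{lem:rows}(1) and (2) at level $\Lambda_{t_*}$, w.h.p.\ conditioning $\mu_{t_1}$ and $\mu_{t_2}$ to satisfy all of $E_{t_*}$ changes them by $o(1)$ in total variation. The conditioned measures depend on $(|J_e|)_{e\in E_{t_*}}$ only through the sets $E_{t_1}$ and $E_{t_2}$.

Condition on $E_{t_*}$, on $\tau$, on all signs and on all other couplings. The variables $\frac N2|J_e|^{-\alpha}$, $e\in E_{t_*}$, are then i.i.d.\ uniform on $[0,2h_0]$. So the edges of $E_{t_*}$ fall independently into $E_{t_2}$, into $D$, or into neither, with probabilities
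\[
\frac{h_0-\theta_2}{2h_0}\,,\qquad\frac{\theta_2-\theta_1}{2h_0}\,,\qquad\frac{h_0+\theta_1}{2h_0}\,.
\]
Shifting $\theta_1$ and $\theta_2$ by the same constant leaves the middle probability unchanged. It changes the other two, which are close to $1/2$, by $O(1/h_0)$. The relative entropy between the two product laws is therefore $O(|E_{t_*}|/h_0^2)$, which has mean $O(1/h_0)$. This proves~\eqref{eq:shift}.

For $\theta,\theta'\ge0$, we have $\p(E_{t(\theta)}\ne E_{t(\theta')})\le|\theta-\theta'|$. Hence $\theta\mapsto P_N(0,\theta)$ is $1$-Lipschitz in total variation. Choose a subsequence along which it converges weakly at all rational $\theta$. It then converges at all $\theta$, to a $1$-Lipschitz family $Q_\theta$. The remaining properties follow from~\eqref{eq:main}.
\end{proof}

\subsection{The law of the overlap in a well}

\begin{proof}[Proof of Theorem~\ref{thm:overlap}]
Propositions~\ref{prop:high}, \ref{prop:low} and~\ref{prop:plateau} give everything except the lower bound on $\p(|q_t|\le\eps)$. Choose $\theta$ with $\psi(\theta)<\eps^2/2$. Put $t_2=t$ and define $t_1$ by $h(t_1)=h(t)+\theta$. By~\eqref{eq:upper}, $\p(|R(\sigma,\sigma')|\le\eps)\ge1/2$ for large $N$.

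We have $\mu_{t_2}\ge p\,\mu_{t_1}$, where $p=\mu_{t_2}(\sigma=\tau\text{ on }V(D))$. Given all other spins, each satisfying assignment of an edge $\{u,v\}\in D$ has probability at least $\frac14e^{-2\beta(r_u+r_v)}$. Hence
\[
p\ge4^{-|D|}\exp\Big(-2\beta\sum_{v\in V(D)}r_v\Big)\,.
\]
Here $|D|=O_\p(1)$, and given $E_{t_1}$ and $E_{t_2}$, each of these $r_v$ is $O_\p(1)$ by~\eqref{eq:tails}. Choose $L$ with $\p(p<1/L)\le1/4$ for large $N$. Then
\[
\p(|q_t|\le\eps)\ge\frac1L\,\p\big(|R(\sigma,\sigma')|\le\eps,\ p\ge1/L\big)\ge\frac1{4L}\,.\qedhere
\]
\end{proof}

\appendix
\section{Deferred proofs}

\subsection{Positivity of the Bethe Hessian}\label{app:bethe}
We use the Ihara--Bass relation between the Bethe Hessian and the non-backtracking matrix (see~\cite{SKZ}), and the trace method for tangle-free graphs of~\cite{BLM}.

\begin{proof}[Proof of Lemma~\ref{lem:bethe}]
Let $\mathsf B$ act on functions of the oriented edges of $\Gamma$ by
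\[
(\mathsf By)_{(u,v)}=\sum_{x\sim v,\ x\ne u}w_{vx}\,y_{(v,x)}\,,
\]
and let $\rho$ be its spectral radius. Suppose that $\mathcal H_z$ has a null vector $f\ne0$ for some $z\in(0,1]$. Put
\[
y_{(u,v)}=\frac{f_v-zw_{uv}f_u}{1-z^2w_{uv}^2}\,,\qquad\text{so that}\qquad f_v=y_{(u,v)}+zw_{uv}y_{(v,u)}\,.
\]
The null vector equation reads $f_v=z\sum_{x\sim v}w_{vx}y_{(v,x)}$. It follows that $y\ne0$ and $y=z\mathsf By$, so $z\rho\ge1$. Since $\mathcal H_0$ is positive definite, by continuity so is $\mathcal H_z$ whenever $z\rho<1$. It remains to show that $\rho\le\sqrt\kappa+o_\p(1)$.

Let $\ell_0=\lfloor c_0\log N\rfloor$. Call a graph tangle-free if each ball of radius $\ell_0$ contains at most one cycle. A graph that is not tangle-free contains a connected subgraph without leaves, with at most $4\ell_0+2$ edges and with one more edge than vertices. The expected number of these in $\Gamma$ is at most $C\ell_0^3d^{4\ell_0+2}/N$. So for small $c_0$, the graph $\Gamma$ is tangle-free w.h.p.

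Fix an integer $m$ and let $\ell=m\ell_0$. Bounding $\rho^{\ell-1}$ by the Frobenius norm of $\mathsf B^{\ell-1}$, and using $|w_e|\ge\tanh(\beta\eta)$ on $\Gamma$, we get
\[
\tanh^2(\beta\eta)\,\rho^{2(\ell-1)}\le\sum_{P,P'}w_Pw_{P'}\,.
\]
The sum is over pairs of non-backtracking walks of length $\ell$ in $\Gamma$ with the same first and last oriented edges, and $w_P$ is the product of the weights along $P$ with multiplicity.

Take the expectation on the event that $\Gamma$ is tangle-free, which does not involve the signs. A pair of walks contributes only if together they cover each edge an even number of times and their union $K$ is tangle-free. Then $K$ has at most $\ell$ edges, and the contribution is at most $(\kappa/N)^{|E(K)|}$.

The graph $K$ is connected and has at most two leaves. If $i=|E(K)|-|V(K)|+1$, then $K$ is a subdivision of a multigraph with at most $3i+1$ edges. So there are at most $\ell^{C(i+1)}$ isomorphism types for each $i$, and each has at most $N^{|V(K)|}$ copies. A graph with at most one cycle has at most two non-backtracking walks of a given length between two given vertices. Cutting a walk into $m$ pieces of length $\ell_0$, we see that $K$ carries at most $(2\ell+2)^{m+1}$ non-backtracking walks of length $\ell$. As $\kappa>1$, the expectation is at most
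\[
\kappa^\ell(2\ell+2)^{2m+2}\sum_{i\ge0}\ell^{C(i+1)}N^{1-i}\le N^2\kappa^\ell\,.
\]
By Markov's inequality, w.h.p.\ $\rho^{2(\ell-1)}\le N^3\kappa^\ell$, and so $\rho\le\sqrt\kappa\,e^{3/(2mc_0)}+o(1)$. Since $m$ is arbitrary, the proof is complete.
\end{proof}

\end{document}
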